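\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\Rb}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title[Crystallization of ionic systems]{On the universal optimality of the square lattice and crystallization of two-dimensional ionic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the energy of two species of oppositely charged particles in the plane, with no lattice, periodicity or density assumption. If opposite charges are separated by a hard core, the alternating square lattice has the least energy per particle for every positive superposition of planar Yukawa kernels. This class of completely monotone potentials contains the Coulomb potential, the screened Coulomb potentials and all Riesz potentials, and the logarithm is a limiting case. For Riesz and logarithmic interactions, all but $O(\sqrt N)$ particles of a ground state have a nearly perfect square environment. The same holds when the hard core is replaced by a sufficiently steep Born repulsion. As a by-product we find the optimal growth rate of Cauchy determinants. No numerical computation is used.
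\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The energy of two competing species}

A \emph{configuration} $X$ consists of $N$ distinct points $x_1,\dots,x_N\in\R^2$, called ions, with charges $q_i\in\{-1,1\}$. It is \emph{neutral} if $\sum q_i=0$. Its energy for a potential $\V$ is
\begin{equation}\label{energy}
\E_\V(X):=\sum_{1\le i<j\le N}q_iq_j\,\V(|x_i-x_j|).
\end{equation}
Collapse is prevented by a hard core: we call $X$ \emph{admissible} if
\begin{equation}\label{core}
|x_i-x_j|\ge1\quad\text{whenever } q_i\ne q_j .
\end{equation}
This covers charged hard disks with any two radii of sum $1$. The case of equal radii and $\V(r)=1/r$ or $-\log r$ is the restricted primitive model of an ionic system.

The expected ground state is the \emph{square crystal} $\mathbb S$, that is, $\Z^2$ with the charges $(-1)^{v_1+v_2}$. Each species forms a square lattice and occupies the centers of the other one. It is a packing of disks exactly when the ratio of the smaller to the larger radius is at least $\sqrt2-1$.

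Two-species energies are well understood when each species is assumed to form a lattice. Building on Montgomery \cite{Mon}, Luo--Wei--Zou \cite{LWZ} showed that, for a repulsive two-species functional and an interval of couplings, the centered square structure is optimal among centered pairs of lattices for all completely monotone potentials. See \cite{LRW,LW} for the logarithmic and Gaussian cases. For ionic interactions, B\'etermin--Kn\"upfer \cite{BK} solved Born's problem of distributing charges on a given lattice. B\'etermin--Faulhuber--Kn\"upfer \cite{BFK} proved optimality results for the rock-salt structure among orthorhombic lattices and conjectured its optimality among all lattices. A numerical phase diagram for charged disks is given in \cite{AML}.

Removing the lattice assumption is the crystallization problem \cite{BL}. For ionic systems, results are available for alternating chains \cite{BKN}, and in the plane for short-range models \cite{FK,KZ}; in Friedrich--Kreutz \cite{FK} all interactions vanish from the distance $\sqrt2$ on. For a single species, the universal optimality of the triangular lattice conjectured in \cite{CK} is the subject of the recent preprint \cite{OAI}, and Muratov--Simon \cite{MS} have announced a computer-assisted proof of planar Wigner crystallization. To our knowledge, the ground state energy of \eqref{energy}--\eqref{core} has not been determined for any long-range potential. We determine it for a class that contains the standard ones.

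\subsection{Universal optimality among all configurations}

For $m>0$ let
\[
\Phi_m(r):=K_0(mr)=\frac12\int_0^\infty e^{-m^2t-\frac{r^2}{4t}}\,\frac{dt}t,
\qquad\text{and let}\quad \Phi_0(r):=-\log r .
\]

\begin{definition}
The class $\mathcal Y$ consists of the potentials $\V=\int_{(0,\infty)}\Phi_m\,d\nu(m)$, where $\nu$ is a nonnegative measure and $\V(r)<\infty$ for all $r>0$.
\end{definition}

These potentials are completely monotone functions of $r^2$. The formulas
\begin{equation}\label{examples}
\frac1{r^s}=\frac{2^{2-s}}{\Gamma(s/2)^2}\int_0^\infty\Phi_m(r)\,m^{s-1}dm,
\qquad
\frac{e^{-br}}r=\frac2\pi\int_0^\infty\Phi_{\sqrt{b^2+k^2}}(r)\,dk
\end{equation}
show that $\mathcal Y$ contains the Riesz potentials for all $s>0$ and the screened Coulomb potentials. By Bernstein's theorem it contains every $\V$ for which $r\V(r)$ is completely monotone in $r$. The \emph{Madelung constant} of $\mathbb S$ is
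\[
M(\V):=\int M_m\,d\nu(m),\qquad
M_m:=-\sum_{v\in\Z^2\setminus\{0\}}(-1)^{v_1+v_2}\Phi_m(|v|).
\]
For instance $M(1/r)=1.6155\cdots$. For the logarithm we set
\[
M(\Phi_0)=M_0:=\log\frac{\Gamma(1/4)^2}{4\sqrt\pi}=0.6173\cdots .
\]

\begin{theorem}[{\bf Universal optimality of the square crystal}]\label{Th1}
Let $\V\in\mathcal Y$. Every admissible configuration of $N$ ions satisfies
\begin{equation}\label{main}
\E_\V(X)\ge-\frac N2\,M(\V).
\end{equation}
The same holds for $\V=-\log r$ if $X$ is neutral. In both cases the constant is optimal: for every even $N$, some neutral subset of $\mathbb S$ with $N$ ions has energy at most $-\frac N2M(\V)+C_\V\sqrt N$.
\end{theorem}

For the Coulomb potential, Onsager's inequality \cite{Ons} gives \eqref{main} with $2$ in place of $1.6155\cdots$. Theorem \ref{Th1} is its sharp form for planar configurations. It identifies the ground state energy per ion of charged hard disks for every radius ratio in $[\sqrt2-1,1]$, which is the whole range in which $\mathbb S$ can be formed.

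By Cauchy's formula, $|\det(1/(a_j-b_k))|=e^{-\E_{\Phi_0}(X)}$ when $X$ has charges $1$ at the $a_j$ and $-1$ at the $b_k$. The logarithmic case therefore reads as follows.

\begin{corollary}
If $a_1,\dots,a_n,b_1,\dots,b_n\in\mathbb C$ and $|a_j-b_k|\ge1$ for all $j,k$, then
\[
\Big|\det\Big(\frac1{a_j-b_k}\Big)_{j,k=1}^n\Big|\le\Big(\frac{\Gamma(1/4)^2}{4\sqrt\pi}\Big)^n=(1.8540\cdots)^n,
\]
and the base cannot be decreased.
\end{corollary}

\begin{remark}
Stack copies of an admissible $X$ at the integer heights of $\R^3$, reversing the charges from one layer to the next. The columns interact through
$\sum_{l\in\Z}(-1)^l(r^2+l^2)^{-1/2}=4\sum_{n\ge0}\Phi_{(2n+1)\pi}(r)\in\mathcal Y$.
So no such stacking has a lower Coulomb energy per ion than sodium chloride.
\end{remark}

\subsection{Crystallization for Riesz potentials}

Let $\V_s=r^{-s}$ for $s>0$ and $\V_0=-\log r$. We write $\E_s=\E_{\V_s}$ and $M=M(\V_s)$. \emph{When $s=0$, all configurations are assumed neutral.}

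We measure the distance to the square crystal locally. Suppose that exactly four other ions lie within distance $6/5$ of $x_i$, and that all four have charge $-q_i$. Number them counterclockwise. Let $1+u_j$ be their distances from $x_i$, and $\frac\pi2+w_j$ the angle from the $j$-th to the next. We then set
\[
\tau_i^2:=\min\{1,\ |u|^2+|w|^2\},
\]
and in all other cases $\tau_i:=1$. An infinite configuration with all $\tau_i=0$ is a rigid copy of $\mathbb S$.

\begin{theorem}[{\bf Crystallization with a hard core}]\label{Th2}
For every $s\ge0$ there is $c>0$ such that every admissible configuration satisfies
\[
\E_s(X)\ge-\frac N2M+c\sum_{i=1}^N\tau_i^2 .
\]
For even $N$, the infimum of $\E_s+\frac N2M$ lies between two positive multiples of $\sqrt N$. In particular, ground states satisfy $\sum_i\tau_i^2=O(\sqrt N)$.
\end{theorem}

Next we remove the hard core and consider the Born--Land\'e energy
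\[
\E_{s,p}(X):=\sum_{i<j}\Big(\frac{\lambda}{|x_i-x_j|^p}+q_iq_j\V_s(|x_i-x_j|)\Big),\qquad p>\max\{s,2\}.
\]
All values $\lambda>0$ are equivalent by dilation. We take
\begin{equation}\label{lambda}
\lambda=\frac f{p\,\zeta_p},\qquad \zeta_p:=\sum_{v\in\Z^2\setminus\{0\}}|v|^{-p},\qquad
f:=\begin{cases}sM,&s>0,\\ 1,&s=0.\end{cases}
\end{equation}
Then $\mathbb S$ is the best of its dilates, and its energy per ion is $\frac12(f/p-M)$.

\begin{theorem}[{\bf Crystallization with Born repulsion}]\label{Th3}
For every $s\ge0$ there are $p_0$ and $c>0$ such that, for $p\ge p_0$, every configuration satisfies
\[
\E_{s,p}(X)\ge\frac N2\Big(\frac fp-M\Big)+c\sum_{i=1}^N\tau_i^2 .
\]
For even $N$, the infimum of $\E_{s,p}-\frac N2(f/p-M)$ lies between two positive multiples of $\sqrt N$. In particular, ground states satisfy $\sum_i\tau_i^2=O(\sqrt N)$.
\end{theorem}

\begin{remark}
Theorem \ref{Th3} concerns the power-law model of \cite[Conjecture 2.7]{BFK}. The conjecture restricts the positions to lattices, allows real charges, and asks for a bound on $p_0-s$ independent of $s$. Here the positions are arbitrary, the charges are $\pm1$, and $p_0$ depends on $s$ in a way that we do not quantify. Our results do not cover Gaussian potentials, which are not in $\mathcal Y$, or the purely repulsive functional of \cite{LWZ}.
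\end{remark}

The proofs use the Dirichlet principle, by which any trial potential gives a lower bound for the energy. For Green functions of non-overlapping domains this idea is classical \cite{Neh}. Trial potentials built on Voronoi cells, combined with Euler's formula, are also used in \cite{MS}, following work of OpenAI on the logarithmic gas. We cut the Green function of the unit square into sectors and reassemble them around each ion, an operation related to Dubinin's dissymmetrization \cite{Dub}. Two facts make the resulting bound exact. First, the diagonal ray of this Green function carries the least energy, whatever the mass $m$. Second, the sectors can be arranged so that every other ray is used on average at most eight times per ion, as in $\mathbb S$.

Section \ref{Pre} contains the Dirichlet principle and the first fact. Section \ref{S3} contains the second fact and the proof of Theorem \ref{Th1}. Theorems \ref{Th2} and \ref{Th3} are proved in Section \ref{S4}, with one perturbation lemma deferred to the appendix.

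\section{Preliminaries: the Dirichlet principle and the Green function of the square}\label{Pre}

Fix $m\ge0$ and write $\Phi_m(x)=\Phi_m(|x|)$, so that $(-\Delta+m^2)\Phi_m=2\pi\delta_0$. Let $B_r$ be the open disk of radius $r$ about $0$, let $Q=(-\frac12,\frac12)^2$, and put
\[
\|\phi\|_m^2:=\frac1{2\pi}\int_{\R^2}\big(|\nabla\phi|^2+m^2\phi^2\big).
\]

By a \emph{domain} we mean a bounded open convex set $D\ni0$. Its Green function is $g_D=\Phi_m-H_D$, where $(-\Delta+m^2)H_D=0$ in $D$ and $H_D=\Phi_m$ on $\partial D$. We extend $g_D$ by zero. It is positive in $D$ and, by convexity, Lipschitz away from $0$. The \emph{Robin constant}
\[
R_m(D):=H_D(0)
\]
decreases when $D$ increases, and it is positive if $m>0$.

By odd reflection, $H_Q$ is smooth on a neighborhood of $\overline Q$. Moreover
\begin{equation}\label{RQ}
R_m(Q)=M_m .
\end{equation}
For $m>0$ this holds because $g_Q=\sum_v(-1)^{v_1+v_2}\Phi_m(\cdot-v)$ in $Q$. For $m=0$ it holds because $Q$ has conformal radius $4\sqrt\pi/\Gamma(1/4)^2$. The maximum principle gives $0<M_m\le\Phi_m(\frac12)$ for $m>0$, so $M(\V)$ is finite on $\mathcal Y$.

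As $m\to0$ we have $\Phi_m=\Phi_0+c_m+o(1)$ locally uniformly, with constants $c_m=O(|\log m|)$. The maximum principle then gives $R_m(D)=R_0(D)+c_m+o(1)$. A neutral configuration has $2\sum_{i<j}q_iq_j=-N$. Hence, for neutral $X$ and any domains $D_i$,
\begin{equation}\label{limit}
2\E_{\Phi_m}(X)+\sum_{i=1}^NR_m(D_i)\longrightarrow2\E_{\Phi_0}(X)+\sum_{i=1}^NR_0(D_i).
\end{equation}

Let $U_X=\sum_iq_i\Phi_m(\cdot-x_i)$. A \emph{trial function} for $X$ is a compactly supported $\psi$ such that $\psi-U_X$ is locally Lipschitz. Let $\psi^{(i)}$ be the value at $x_i$ of $\psi-q_i\Phi_m(\cdot-x_i)$, and let $\Omega_\varepsilon=\R^2\setminus\bigcup_i(x_i+B_\varepsilon)$. Define
\[
\J(\psi):=\lim_{\varepsilon\to0}\Big(\frac1{2\pi}\int_{\Omega_\varepsilon}\big(|\nabla\psi|^2+m^2\psi^2\big)-N\Phi_m(\varepsilon)\Big)-2\sum_iq_i\psi^{(i)} .
\]
If no configuration is named, we mean the single charge $1$ at the origin.

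\begin{lemma}\label{Dir}
{\rm(a)} If $m>0$ and $\psi$ is a trial function for $X$, then $2\E_{\Phi_m}(X)\ge-\J(\psi)$.

{\rm(b)} If a trial function $\psi$ vanishes outside a domain $D$, then $\J(\psi)=R_m(D)+\|\psi-g_D\|_m^2$.
\end{lemma}

\begin{proof}
Let $\phi=\psi-U_X$. Green's formula on $\Omega_\varepsilon$ gives
\begin{align*}
\frac1{2\pi}\int_{\Omega_\varepsilon}\big(|\nabla U_X|^2+m^2U_X^2\big)&=N\Phi_m(\varepsilon)+\sum_iq_iU_X^{(i)}+o(1),\\
\frac1{2\pi}\int_{\Omega_\varepsilon}\big(\nabla U_X\cdot\nabla\phi+m^2U_X\phi\big)&=\sum_iq_i\phi(x_i)+o(1).
\end{align*}
Since $\sum_iq_iU_X^{(i)}=2\E_{\Phi_m}(X)$, we get $\J(\psi)=-2\E_{\Phi_m}(X)+\|\phi\|_m^2$, which proves (a). The same computation in $D$, with $g_D$ in place of $U_X$, proves (b).
\end{proof}

From now on $g=g_Q$, written in polar coordinates $(r,\theta)$. For $0\le\theta\le\frac\pi4$ the ray of angle $\theta$ leaves $Q$ at $r=\rho(\theta):=1/(2\cos\theta)$. We define the \emph{energy of this ray} by
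\[
\W(\theta):=2M_m+\lim_{\varepsilon\to0}\Big(\int_\varepsilon^{\rho(\theta)}\Big(g_r^2+\frac{g_\theta^2}{r^2}+m^2g^2\Big)r\,dr-\Phi_m(\varepsilon)\Big),
\]
and we put $\W_*:=\W(\frac\pi4)$. Since $H_Q$ is smooth, the limit is uniform in $\theta$ and may be differentiated under the integral sign.

\begin{lemma}\label{ray}
For every $m\ge0$ and $0\le\theta<\frac\pi4$ we have $\W(\theta)>\W_*$.
\end{lemma}

\begin{proof}
Let $\mathcal H(\theta)=\W(\theta)-2\int_0^{\rho}g_\theta^2\,dr/r$. The equation $(rg_r)_r+g_{\theta\theta}/r=m^2rg$ yields
\[
\partial_\theta\Big[\Big(g_r^2-\frac{g_\theta^2}{r^2}+m^2g^2\Big)r\Big]=2\,\partial_r(rg_rg_\theta).
\]
As $r\to0$ we have $rg_rg_\theta\to0$. At $r=\rho(\theta)$ we have $g=0$, and hence $g_\theta=-\rho'g_r$. With all terms evaluated at $r=\rho(\theta)$, it follows that
\[
\mathcal H'=\rho\rho'\Big(g_r^2-\frac{g_\theta^2}{\rho^2}\Big)+2\rho g_rg_\theta=-\rho\rho'|\nabla g|^2 .
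\]
By Hopf's lemma this is negative on $(0,\frac\pi4)$. By symmetry $g_\theta=0$ on the diagonal. Therefore $\W(\theta)\ge\mathcal H(\theta)>\mathcal H(\frac\pi4)=\W_*$.
\end{proof}

By \eqref{RQ}, Lemma \ref{Dir}(b) and the symmetries of $Q$, we have $M_m=\J(g)=\frac4\pi\int_0^{\pi/4}\W$. Thus
\begin{equation}\label{mu}
M_m=\W_*+4\mu_m,\qquad \mu_m:=\frac1\pi\int_0^{\pi/4}(\W-\W_*)\,d\theta>0 .
\end{equation}

A \emph{folding} is a continuous, piecewise linear function $\vartheta$ with values in $[0,\frac\pi4]$ whose slope is $\pm1$ wherever $\vartheta<\frac\pi4$. We write $n_\vartheta(\theta)$ for the number of points at which $\vartheta=\theta$.

\begin{lemma}\label{fold}
If $\vartheta$ is a folding on $\R/2\pi\Z$, then $g^\vartheta(r,\omega):=g(r,\vartheta(\omega))$ is a trial function. It vanishes for $r\ge\rho(\vartheta(\omega))$, and
\[
\J(g^\vartheta)\le\W_*+\frac1{2\pi}\int_0^{\pi/4}n_\vartheta(\theta)\big(\W(\theta)-\W_*\big)\,d\theta .
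\]
\end{lemma}

\begin{proof}
The map $(r,\omega)\mapsto(r,\vartheta(\omega))$ of the plane is Lipschitz and preserves $\Phi_m$. So $g^\vartheta-\Phi_m$ is locally Lipschitz, with value $-M_m$ at $0$. Since $|\vartheta'|\le1$, we have $\J(g^\vartheta)\le\frac1{2\pi}\int_0^{2\pi}\W(\vartheta(\omega))\,d\omega$. Subtract $\W_*$ and change variables on $\{\vartheta<\frac\pi4\}$.
\end{proof}

\section{Universal optimality: Proof of Theorem \ref{Th1}}\label{S3}

The main result of this section is the following bound. Its last term will be needed only for Theorem \ref{Th2}. For $0<\delta<\frac12$, an ion is \emph{compressed} if another ion lies at distance less than $1-\delta$ from it. Let $N_\delta$ be the number of compressed ions.

\begin{proposition}\label{P1}
For $m>0$ and admissible $X$,
\[
2\E_{\Phi_m}(X)\ge-NM_m+c(m,\delta)N_\delta ,
\]
where $c(m,\delta)>0$ is nonincreasing in $m$.
\end{proposition}

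We may assume $N\ge3$, replacing $X$ by three distant copies if necessary. The energy is continuous and being compressed is an open condition. After a small dilation and a smaller perturbation, we may therefore assume that no three ions are collinear or form a right triangle, and that no four lie on a circle.

Let $V_i$ be the Voronoi cells, $\Gamma$ the union of their boundaries, and $d(y)$ the distance from $y$ to the nearest ion. Every vertex of $\Gamma$ has degree three and is the circumcenter of a Delaunay triangle. If $\Gamma$ has $k$ unbounded edges, then by Euler's formula it has $2N-2-k$ vertices.

Consider the edge between $V_i$ and $V_j$. It is \emph{mixed} if $q_i\ne q_j$ and \emph{pure} otherwise. For $y$ on this edge, let $\alpha(y)\in[0,\frac\pi2)$ be the angle at $x_i$ between $y$ and $x_j$, so that
\begin{equation}\label{alpha}
2d(y)\cos\alpha(y)=|x_i-x_j| .
\end{equation}
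We measure the \emph{length} of a piece of the edge by the angle it subtends at $x_i$, or equivalently at $x_j$. Slopes of functions on $\Gamma$ refer to this length. A vertex is \emph{pure} if its three ions have the same charge. Otherwise it is \emph{mixed}, and then it has two mixed edges and one pure edge. On mixed edges $d\ge\frac12$, and we put
\[
\beta(y):=\min\Big\{\arccos\frac1{2d(y)},\ \frac\pi4\Big\}.
\]

\begin{lemma}\label{graph}
There is a folding $\vartheta$ on $\Gamma$ such that
\begin{itemize}
\item $\vartheta=\frac\pi4$ wherever $d>1/\sqrt2$;
\item $\vartheta\le\beta$ on the mixed edges;
\item $n_\vartheta(\theta)\le4N$ for all but finitely many $\theta\in(0,\frac\pi4)$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct $\vartheta$ with $\vartheta=\beta$ at all mixed vertices.

\medskip\noindent{\bf Step 1: mixed edges.}
Let the two ions of the edge be at distance $h\ge1$. By \eqref{alpha}, $\beta=\min\{\arccos(h^{-1}\cos\alpha),\frac\pi4\}$. This function is $1$-Lipschitz along the edge, since $\sin\alpha\le\sqrt{h^2-\cos^2\alpha}$.

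The part of the edge where $d\le1/\sqrt2$ is empty or a segment $[y_1,y_2]$. Outside it we set $\vartheta=\beta=\frac\pi4$. On the segment $\alpha\le\beta$, so its length $\ell$ is at most $\alpha(y_1)+\alpha(y_2)\le\beta(y_1)+\beta(y_2)$. At length $t$ from $y_1$ we set
\[
\vartheta=\max\{\beta(y_1)-t,\ \beta(y_2)-(\ell-t)\}.
\]
Then $0\le\vartheta\le\beta$, and $\vartheta=\beta$ at $y_1$ and $y_2$. There are at most two monotone branches, one for each end of the edge. If that end is a vertex $v$, the branch takes only values $\le\beta(v)$.

\medskip\noindent{\bf Step 2: the edges at a vertex.}
Let the Delaunay triangle of a vertex $v$ have angles $A_1,A_2,A_3$. The edge dual to the side opposite $A_j$ leaves $v$ in the direction of the outer normal of that side. On this edge $\alpha(v)=|\frac\pi2-A_j|$. If $A_j<\frac\pi2$, the edge \emph{descends} from $v$, meaning that $d$ decreases as we leave $v$. If $A_j>\frac\pi2$, it \emph{ascends}. We note two consequences.

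(i) At most one edge ascends from $v$. If one does, the other two have larger values of $\alpha(v)$, because $\frac\pi2-A_2>A_1-\frac\pi2$.

(ii) If $v$ is mixed and $d(v)<1/\sqrt2$, then its pure edge descends, with
\begin{equation}\label{start}
\alpha(v)\ge\frac\pi2-2\beta(v)>\frac\pi4-\beta(v).
\end{equation}
Indeed, two sides of the triangle join opposite charges. The angles opposite them have sine at least $1/(2d(v))=\cos\beta(v)$, so each is at least $\frac\pi2-\beta(v)$. The third angle is thus at most $2\beta(v)<\frac\pi2$.

\medskip\noindent{\bf Step 3: pure edges.}
Start at a mixed vertex $v$ with $d(v)<1/\sqrt2$ and move along its pure edge. After a length $t$, set $\vartheta=\beta(v)+t$. On reaching a vertex, continue along both other edges. Stop when $\vartheta=\frac\pi4$.

We claim that during this process $d$ decreases, $\alpha+\vartheta>\frac\pi4$, and every new vertex is pure. The first two properties hold at the start by (ii). Along an edge $\alpha+\vartheta$ is constant. Hence $\alpha$ stays positive, and $d$ keeps decreasing by \eqref{alpha}. If we reach a vertex $v'$, we arrive along a pure edge which ascends from $v'$, and $d(v')<1/\sqrt2$. By (ii), $v'$ is pure. By (i), its other two edges descend and $\alpha$ jumps upwards. This proves the claim.

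From any point that we have visited, the path back to $v$ is found by following the unique direction of increasing $d$ up to the first mixed vertex. So the visited set is a tree, and the trees of different $v$ are disjoint. On the remainder of the pure edges we set $\vartheta=\frac\pi4$. Together with Step 1, this defines a folding on $\Gamma$ with the first two properties.

\medskip\noindent{\bf Step 4: counting.}
Let $\theta\in(0,\frac\pi4)$ differ from the values of $\vartheta$ at the vertices. Assign each branch of Step 1 to its end, and each segment of a tree to the vertex from which it descends. Each such piece takes the value $\theta$ at most once.

A pure vertex receives at most two pieces. A mixed vertex $v$ receives at most two pieces with values $\le\beta(v)$ and at most one with values $\ge\beta(v)$. Thus every vertex accounts for at most two solutions of $\vartheta=\theta$, and every end at infinity for at most one. Hence $n_\vartheta(\theta)\le2(2N-2-k)+k\le4N$.
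\end{proof}

\noindent{\bf Proof of Proposition \ref{P1}.}
Let $\vartheta_i(\omega)$ be the value of $\vartheta$ at the point where the ray from $x_i$ with angle $\omega$ leaves $V_i$. Put $\vartheta_i(\omega)=\frac\pi4$ if the ray stays in $V_i$. Each $\vartheta_i$ is a folding on the circle. Every edge bounds two cells, so $\sum_in_{\vartheta_i}\le8N$ almost everywhere. Define
\[
\psi(x):=q_i\,g^{\vartheta_i}(x-x_i),\qquad x\in V_i .
\]
At a point $y$ of a pure edge, both definitions give $q_i\,g(d(y),\vartheta(y))$. On a mixed edge both give $0$, because $d(y)\ge\rho(\beta(y))\ge\rho(\vartheta(y))$. So $\psi$ is a trial function for $X$.

Extend the integral over each $V_i$ to the whole plane. Lemmas \ref{Dir}(a), \ref{fold} and \ref{ray}, together with \eqref{mu}, give
\begin{equation}\label{chain}
-2\E_{\Phi_m}(X)\le\J(\psi)\le\sum_i\J(g^{\vartheta_i})\le N\W_*+4N\mu_m=NM_m .
\end{equation}

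Finally let $x_i$ be compressed, and put $r_0=\frac12-\frac\delta4$. For all $\omega$ in an arc of length $c(\delta)>0$, the part $r\ge r_0$ of the ray lies outside $V_i$. On $r_0\le r\le1/\sqrt2$ the function $g^{\vartheta_i}$ passes from a value at least $\min_{|x|=r_0}g$ to $0$. By the Cauchy--Schwarz inequality, the energy added for this ion in the second inequality of \eqref{chain} is at least $c'(\delta)(\min_{|x|=r_0}g)^2$. This number is positive, and it is nonincreasing in $m$ by the maximum principle. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{Th1}.}
Integrating Proposition \ref{P1} against $\nu$ gives \eqref{main}. The logarithmic case follows from \eqref{limit}.

For the upper bound, divide $\mathbb S$ into $2\times2$ blocks. The interaction of two blocks which differ by the translation $2n\ne0$ is an average of $\partial_1^2\partial_2^2\Phi_m$ over $2n+[-1,1]^2$. Since $|\nabla^4\Phi_m(x)|\le C|x|^{-4}e^{-m|x|/2}$, it is $O(e^{-m/2}|n|^{-4})$ uniformly in $m$.

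Let $X_L$ be a square of $L^2$ blocks. For $m>0$ all lattice sums converge absolutely, and $\mathbb S$ has energy $-2M_m$ per block. The translation $2n$ moves at most $2L|n|$ blocks out of $X_L$. Hence
\[
\big|\E_{\Phi_m}(X_L)+2L^2M_m\big|\le Ce^{-m/2}L .
\]
We integrate this against $\nu$, using $e^{-m/2}\le C\Phi_m(\frac14)$, or we let $m\to0$. This proves the claim for $N=4L^2$. For general even $N$, add $O(\sqrt N)$ pairs of adjacent ions of $\mathbb S$, far from $X_L$ and from one another. \qed

\section{Proof of Theorem \ref{Th2} and Theorem \ref{Th3}}\label{S4}

Fix $s\ge0$. Let $\nu$ be the measure in the first formula of \eqref{examples} if $s>0$, and the unit mass at $m=0$ if $s=0$. Put
\[
\Rb(D):=\int R_m(D)\,d\nu(m),\qquad \mu:=\int\mu_m\,d\nu(m).
\]
Then $\Rb(Q)=M$. For $m>0$, the constant folding $\frac\pi4$ shows that $\W_*\ge R_m(B_{1/\sqrt2})>0$. So $\mu_m\le M_m/4$, and $0<\mu<\infty$. By scaling,
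\begin{equation}\label{scale}
\Rb(aD)=a^{-s}\Rb(D)\quad(s>0),\qquad \Rb(aD)=\Rb(D)-\log a\quad(s=0).
\end{equation}
As $\Rb$ is monotone, it is therefore continuous for Hausdorff convergence of domains. In this section the constants $c,C>0$ do not depend on $X$, $N$ or $p$.

We use three lemmas on Robin constants. The first one localizes the energy. Let
\[
C_i:=\{x\in B_1:\ 2x\cdot(x_j-x_i)<|x_j-x_i|^2\ \text{ whenever }q_j\ne q_i\}.
\]

\begin{lemma}\label{cells}
Every configuration satisfies $2\E_s(X)\ge-\sum_i\Rb(C_i)$.
\end{lemma}

\begin{proof}
Let $m>0$ and $g_i=g_{C_i}(\cdot-x_i)$. The sets $x_i+C_i$ and $x_j+C_j$ are disjoint when $q_i\ne q_j$. So $\psi=\max_{q_i=1}g_i-\max_{q_i=-1}g_i$, where an empty maximum is $0$, is a trial function which equals $q_ig_i$ near $x_i$. Its energy density is almost everywhere at most the sum of those of the $g_i$. Hence $\J(\psi)\le\sum_iR_m(C_i)$. Apply Lemma \ref{Dir}(a), and then integrate in $m$ or use \eqref{limit}.
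\end{proof}

\begin{lemma}\label{degree}
Let $k\ge0$, let $b_1,\dots,b_k\in\R^2$ satisfy $|b_j|\ge1$, and put
\[
D(b):=\{x\in B_{1/\sqrt2}:\ 2x\cdot b_j<|b_j|^2\ \text{ for all }j\}.
\]
Then $\Rb(D(b))\le M+\mu(k-4)$. Equality holds only if $k=4$ and the $b_j$ form a rotated copy of $\{(\pm1,0),(0,\pm1)\}$.
\end{lemma}

\begin{proof}
Use the folding
\begin{equation}\label{simple}
\vartheta(\omega)=\min\Big\{\frac\pi4,\ \operatorname{dist}\big(\omega,\{\arg b_j\}_j\big)\Big\}.
\end{equation}
Then $n_\vartheta\le2k$ on $(0,\frac\pi4)$, and $g^\vartheta$ vanishes outside $D=D(b)$. By Lemmas \ref{Dir}(b), \ref{ray} and \ref{fold},
\begin{equation}\label{gap}
R_m(D)+\|g^\vartheta-g_D\|_m^2=\J(g^\vartheta)\le\W_*+k\mu_m=M_m+\mu_m(k-4).
\end{equation}
Integration in $m$ gives the inequality.

If equality holds, then $g^\vartheta=g_D$ for some $m$. For $k=0$ this contradicts Hopf's lemma, since $\nabla g=0$ at the corners of $Q$. For $k\ge1$, $g_D$ agrees on an open sector with the Green function of a rotated copy $Q'$ of $Q$. By analyticity the two agree on $D\cap Q'$. Each is positive in its domain and zero on the boundary, so $D=Q'$. Then $\Rb(D)=M$, which forces $k=4$, and the four lines are the sides of $Q'$.
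\end{proof}

For small $u,w\in\R^4$ with $\sum w_j=0$, let $P(u,w)$ be the quadrilateral whose sides are at distances $\frac12(1+u_j)$ from $0$ and whose consecutive outer normals make the angles $\frac\pi2+w_j$. The next lemma is proved in the appendix. Recall $f$ from \eqref{lambda}.

\begin{lemma}\label{expansion}
There are $c,C_0>0$ such that, for all small $(u,w)$,
\[
\Rb(P(u,w))\le M-\frac f4\sum_ju_j+C_0|u|^2-c|w|^2 .
\]
\end{lemma}

We now classify the ions. Fix $\varepsilon>0$ so small that Lemma \ref{expansion} applies for $|u|^2+|w|^2\le\varepsilon^2$, that the terms $O(\varepsilon)$ below are less than $\frac1{100}$, and that
\begin{equation}\label{eps}
\frac f{100\,\varepsilon}\ge C_0+1 .
\end{equation}
The number $\delta<\varepsilon/100$ will be fixed in the proof of Proposition \ref{P2}.

A \emph{bond} joins two uncompressed ions of opposite charge at distance less than $\sqrt2(1-\delta)$. Bonds do not cross. Indeed, a convex quadrilateral with sides $\ge1-\delta$ has an angle $\ge\frac\pi2$, hence a diagonal $\ge\sqrt2(1-\delta)$. The bond graph is thus planar and bipartite, and it has at most $2N$ edges. Its degrees $k_i$ are bounded and satisfy
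\begin{equation}\label{Euler}
\sum_i(k_i-4)\le0 .
\end{equation}

An ion $x_i$ is \emph{good} if there is no compressed ion within distance $2$ of it, $k_i=4$, and the lengths $1+u_j$ and angles $\frac\pi2+w_j$ of its bonds satisfy $|u|^2+|w|^2\le\varepsilon^2$. It is \emph{regular} if all ions within distance $2$ of it, itself included, are good. We need two observations.

\emph{A good ion has no other ion within distance $6/5$ except its four bonded neighbors, so that $\tau_i^2=|u|^2+|w|^2$.} An additional ion at distance $t\in[1-\delta,\frac65]$ would make an angle at most $\frac\pi4+\varepsilon$ with one of the bonds. It would lie within $\sqrt{t^2+1-\sqrt2\,t}+O(\varepsilon)<0.9$ of that neighbor, and so it would be compressed.

\emph{For a regular ion, $C_i$ is a rotated copy of $P(u,w)$.} Since $P(u,w)\subset B_{0.72}$, we only have to exclude an unbonded ion $x_j$ of opposite charge at a distance $t\in[\sqrt2(1-\delta),1.44]$. By the same formula, $x_j$ would lie within distance $1.1$ of a neighbor of $x_i$. That neighbor has the charge of $x_j$, which is impossible because $x_j$ is good.

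Let $N_{\rm irr}$ be the number of ions that are not regular. Write $\sum_{\rm reg}$ for sums over the regular ions, and put
\[
\mathcal U:=\sum_{\rm reg}\sum_{j=1}^4u_j,\qquad \D:=N_{\rm irr}+\sum_{\rm reg}\big(|u|^2+|w|^2\big)\ \ge\ \sum_i\tau_i^2 .
\]
Let $\bar r_i$ be the minimum of $1$ and the distance from $x_i$ to the nearest ion of opposite charge. The two theorems follow from the next two propositions.

\begin{proposition}\label{P2}
If $\delta$ is fixed small enough, every configuration satisfies
\[
2\E_s(X)+NM\ge\frac f4\,\mathcal U-(C_0+1)\sum_{\rm reg}|u|^2+c\,\D-C\sum_{\rm compressed}\bar r_i^{\,-s-1}.
\]
\end{proposition}

\begin{proposition}\label{P3}
There are numbers $\eta_p\to0$ such that, for large $p$ and every configuration,
\[
\lambda\sum_{i\ {\rm regular}}\ \sum_{j\ne i}|x_i-x_j|^{-p}\ge\frac fp\,N-\frac f4\,\mathcal U+(C_0+1)\sum_{\rm reg}|u|^2-\eta_p\D .
\]
\end{proposition}

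\noindent{\bf Proof of Theorems \ref{Th2} and \ref{Th3}.}
If $X$ is admissible, then $\bar r_i=1$, and $0\le u_j\le\varepsilon$ at regular ions. Proposition \ref{P2} and \eqref{eps} give
\[
2\E_s(X)+NM\ge c\D-CN_\delta .
\]
Proposition \ref{P1}, integrated in $m$ or combined with \eqref{limit}, gives $N_\delta\le C(2\E_s(X)+NM)$. These two bounds prove the inequality of Theorem \ref{Th2}.

Now let $X$ be arbitrary. If a compressed ion has its nearest neighbor at distance $r_i$, then $r_i\le\bar r_i$ and
\[
\lambda r_i^{-p}\ge\lambda(1-\delta)^{s+1-p}\,\bar r_i^{\,-s-1}.
\]
The coefficient tends to infinity with $p$. So for large $p$ the repulsion felt by the compressed ions absorbs the last term of Proposition \ref{P2}. Adding Proposition \ref{P3}, we obtain
\[
2\E_{s,p}(X)\ge N\Big(\frac fp-M\Big)+(c-\eta_p)\D ,
\]
which proves the inequality of Theorem \ref{Th3}.

The upper bounds of order $\sqrt N$ follow from Theorem \ref{Th1}, since a subset of $\mathbb S$ has repulsive energy at most $N\lambda\zeta_p/2=Nf/(2p)$.

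For the lower bounds, call an ion defective if $\tau_i>\frac1{10}$, and let $N'$ be the number of such ions. Tile the plane by squares of side $3$ and mark those which contain a nondefective ion. At least $c(N-N')$ squares are marked, so at least $c\sqrt{N-N'}$ unmarked squares share a side with a marked one. The ion nearest to the center of such a square lies within distance $5$ of it. This ion is defective, for otherwise it would be at distance at least $\frac32$ from the center and one of its four neighbors would be nearer. Hence $N'\ge c\sqrt{N-N'}$, and $\sum_i\tau_i^2\ge c\sqrt N$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{P2}.}
Let $\Delta_i=M+\mu(k_i-4)-\Rb(C_i)$. Lemma \ref{cells} and \eqref{Euler} give $2\E_s(X)+NM\ge\sum_i\Delta_i$. We distinguish three cases, with constants independent of $\delta$.

\medskip\noindent{\bf Case A: $x_i$ is regular.}
By Lemma \ref{expansion}, $\Delta_i\ge\frac f4\sum_ju_j-C_0|u|^2+c|w|^2$.

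\medskip\noindent{\bf Case B: there is a compressed ion within distance $2$ of $x_i$.}
Since $C_i\supset B_{\bar r_i/2}$, \eqref{scale} gives $\Delta_i\ge-C\bar r_i^{\,-s-1}$. Uncompressed ions have $\bar r_i\ge\frac12$, and only boundedly many of them lie within distance $4$ of any point. So these $\Delta_i$ add up to at least $-C\sum_{\rm compressed}\bar r_i^{\,-s-1}$.

\medskip\noindent{\bf Case C: all other ions.}
Let $b_1,\dots,b_{k_i}$ be the bond vectors at $x_i$ divided by $1-\delta$. They have lengths in $[1,\sqrt2]$ and mutual distances at least $1$, and $C_i\supset(1-\delta)D(b)$. Lemma \ref{degree} and \eqref{scale} give $\Delta_i\ge-C\delta$.

If moreover $x_i$ is not good, then either $k_i\ne4$, or the lengths and angles of $b$ satisfy $|u|^2+|w|^2\ge\varepsilon^2/4$. Such tuples form a compact set, independent of $\delta$, on which Lemma \ref{degree} is strict. So in this situation $\Delta_i\ge c_1-C\delta$, with $c_1=c_1(\varepsilon)>0$.

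\medskip
Let $N_1$ be the number of ions of Case C that are not good. Every irregular ion lies within distance $4$ of one of these or of a compressed ion. Hence $N_{\rm irr}\le C(N_1+N_\delta)$, and Case C contributes at least
\[
c_1N_1-C\delta N_{\rm irr}\ge\Big(\frac{c_1}C-C\delta\Big)N_{\rm irr}-c_1N_\delta .
\]
Fix $\delta$ so that the coefficient of $N_{\rm irr}$ is positive, and add the three cases. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{P3}.}
Distant pairs are expressed through bonds, following the strategy of Theil \cite{Theil} (see \cite{BDP} for the square lattice). A \emph{dart} is an oriented bond which starts at a regular ion. There are $4N_{\rm reg}$ darts, where $N_{\rm reg}=N-N_{\rm irr}$.

\medskip\noindent{\bf Step 1: nearest neighbors.}
The convex function $\varphi(t)=(1+t)^{-p}-1+pt$ satisfies $\varphi''\ge p^2/10$ on $(-1,1/p]$. Therefore $\varphi(t)\ge\frac1{20}\min\{p^2t^2,p|t|\}$. For large $p$ we have $\lambda p\ge f/5$ and $p\ge1/\varepsilon$. By \eqref{eps}, $\lambda\varphi(t)\ge(C_0+1)t^2$ for $|t|\le\varepsilon$. So the darts contribute at least
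\begin{equation}\label{near}
\lambda\big(4N_{\rm reg}-p\,\mathcal U\big)+(C_0+1)\sum_{\rm reg}|u|^2 .
\end{equation}

\noindent{\bf Step 2: walks.}
Identify $\R^2$ with $\mathbb C$. Let $v=a+\ii b$, with integers $a\ge1$, $b\ge0$ and $n:=a+b\ge2$. Starting with a given dart, walk $a$ bonds straight ahead, turn left, and walk $b$ bonds straight ahead. At a regular ion reached through its bond $j$, going straight means leaving by the bond $j+2$, and turning left means leaving by the bond $j-1$. The walk stops early if it reaches an irregular ion.

Give an irregular ion the weight $1$ and a regular one the weight $\tau_i^2$. Let $S$ be the sum of the weights along the walk, including its first and last ions. For fixed $v$ and $l$, the $l$-th dart of a walk determines the first one. So the sum of $S$ over all starting darts is at most $Cn\D$.

Call the walk \emph{tame} if $S\le c_0n^{-4}$, where $c_0<1$ is a small absolute constant. For each $v$, at most $Cn^5\D$ walks are not tame. A tame walk meets only regular ions. In the frame of its first dart, it ends at
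\[
z=\sum_{l=1}^n(1+u^{(l)})\exp\big(\ii(\omega_l+t_2+\dots+t_l)\big).
\]
Here $\omega_l=0$ for $l\le a$ and $\omega_l=\frac\pi2$ for $l>a$, and $1+u^{(l)}$ is the length of the $l$-th dart. If this dart is the bond $j$ of its ion, then $t_l=w_{j-2}+w_{j-1}$ when the walk goes straight and $t_l=-w_j$ when it turns left. In both cases the sum of $t_l$ over $j=1,\dots,4$ is zero.

We have $|z-v|\le Cn^{3/2}S^{1/2}$, and the four darts at the starting ion deviate from right angles by at most $CS^{1/2}$. Fix one frame at this ion. If $c_0$ is small, the tame walk along its $j$-th dart ends within distance $\frac14$ of $\ii^{\,j-1}v$. These points of $\Z^2$ are distinct and have modulus greater than $1$. So the tame walks from a given ion end at distinct ions, none of which is the ion itself or one of its neighbors.

\medskip\noindent{\bf Step 3: summation.}
For a tame walk, Taylor's formula gives
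\[
\frac{|z|^2-|v|^2}{2|v|^2}=\sum_{l=1}^n\gamma_lu^{(l)}+\sum_{l=2}^n\gamma_l't_l+O(nS).
\]
The coefficients depend only on $v$ and are bounded, and $\sum_l\gamma_l=1$ by homogeneity. Sum over the tame walks with a given $v$. The $l$-th dart runs once through all darts, with at most $Cn^5\D$ exceptions. Hence $\sum u^{(l)}=\mathcal U+O(n^5\D)$ and $\sum t_l=O(n^5\D)$. By the convexity of $t\mapsto t^{-p/2}$,
\[
\sum_{\rm tame}|z|^{-p}\ge|v|^{-p}\sum_{\rm tame}\Big(1-p\,\frac{|z|^2-|v|^2}{2|v|^2}\Big)\ge|v|^{-p}\big(4N_{\rm reg}-p\,\mathcal U-Cpn^6\D\big).
\]
Multiply by $\lambda$, sum over $v$ and add \eqref{near}. Since $1+\sum_v|v|^{-p}=\zeta_p/4$ and $\lambda p\zeta_p=f$, we obtain the proposition with
\[
\eta_p=\frac fp+C\sum_{v\in\Z^2,\ |v|>1}|v|^{6-p}\longrightarrow0 . \qquad\qed
\]

\section{Appendix: the proof of Lemma \ref{expansion}}

\noindent{\bf Step 1: smoothness.}
Normalize $P=P(u,w)$ so that its first outer normal is $(1,0)$. By cutting off the bilinear map of $\overline Q$ onto $\overline P$, we obtain diffeomorphisms $\overline Q\to\overline P$ which depend smoothly on $(u,w)$. They equal the identity on $B_{1/3}$, and everywhere when $u=w=0$.

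Let $\chi\in C_c^\infty(B_{1/3})$ equal $1$ on $B_{1/4}$. Then $\phi=g_P-\chi\Phi_m\in H_0^1(P)$ solves
\[
(-\Delta+m^2)\phi=F_m:=2\nabla\chi\cdot\nabla\Phi_m+\Phi_m\Delta\chi .
\]
Let $A_m(u,w)$ be the pull-back to $H_0^1(Q)$ of the quadratic form of $-\Delta+m^2$ on $P$. By Lemma \ref{Dir}(b),
\[
R_m(P)=\J(\chi\Phi_m)-\frac1{2\pi}\big\langle F_m,A_m(u,w)^{-1}F_m\big\rangle .
\]
Uniformly in $m$, the form $A_m$ is comparable to $\|\cdot\|_m^2$, and its derivatives in $(u,w)$ up to order three are bounded by $C\|\cdot\|_m^2$. So the derivatives of $R_m(P)$ of orders one to three are $O(\|F_m\|_{L^2}^2)$. For $m>0$ we have $\|F_m\|_{L^2}\le C(1+|\log m|)e^{-m/5}$, so this bound is $\nu$-integrable. Hence $\Rb(P(u,w))$ is $C^2$ near $0$.

At $0$, the four derivatives in the $u_j$ are equal by symmetry, and their sum is $-f$ by \eqref{scale}. It follows that
\begin{equation}\label{taylor}
\Rb(P(u,w))\le\Rb(P(0,w))-\frac f4\sum_ju_j+C|u|(|u|+|w|).
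\end{equation}

\noindent{\bf Step 2: the angles.}
Let $P=P(0,w)$, and let $\vartheta$ be the folding \eqref{simple} of its four unit normals. As in \eqref{gap},
\begin{equation}\label{angle}
R_m(P)\le M_m-\|g^\vartheta-g_P\|_m^2 .
\end{equation}
Since $\sum_jw_j=0$, the largest component $w_*$ of $w$ is at least $|w|/4$. Measure $\omega$ from the bisector of the corresponding angle, and consider the sector $\Sigma=\{\frac14<r<\frac13,\ |\omega|<\frac\pi8\}$.

In $\Sigma$ we have $\vartheta=\frac\pi4$ for $|\omega|\le w_*/2$, and $|\vartheta'|=1$ elsewhere. As $g_\theta=0$ on the diagonal, $g^\vartheta$ is $C^1$ in $\Sigma$, and there
\[
(-\Delta+m^2)(g^\vartheta-g_P)=r^{-2}g_{\theta\theta}\big(r,\tfrac\pi4\big)\,\mathbf 1_{\{|\omega|<w_*/2\}} .
\]
The function $g_{\theta\theta}(\cdot,\frac\pi4)$ does not vanish on any interval. Otherwise $g_\theta$, which solves the same equation as $g$, would have zero Cauchy data on a segment. Then $g$ would be radial, which it is not.

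Test the last equation against $g_{\theta\theta}(r,\frac\pi4)\chi_1(r)\chi_2(\omega)$. Here $\chi_1\chi_2\ge0$ is a fixed nonzero cutoff supported in $\Sigma$, with $\chi_2=1$ for $|\omega|\le\frac\pi{16}$. We get $\|g^\vartheta-g_P\|_m\ge c(m)|w|$ for all $w$ in a neighborhood of $0$ independent of $m$, with $c(m)$ positive and continuous.

Integrating \eqref{angle} now gives $\Rb(P(0,w))\le M-c|w|^2$. Together with \eqref{taylor} and Young's inequality, this proves Lemma \ref{expansion}. \qed

\end{document}
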